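\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\pH}{{}^{\mathfrak p}\!H}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\double}[3]{{#1}{\backslash}{#2}{/}{#3}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
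\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{example}[lemma]{Example}

\title{A Finiteness Criterion for Double Coset Collections in Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a reductive algebraic group in any characteristic, $X$ any
reductive subgroup and $P$ a parabolic subgroup. We prove that
$\double XGP$ is finite exactly when $\dim (G/P)^S\le\dim C_X(S)/S$ for
all tori $S\le X$. The largest amount by which this inequality fails is
the number of parameters on which the double cosets depend. Finiteness
comes from perverse sheaves on a compactification of $X$, and
infiniteness from a count of dimensions. As an application we complete
the list of finite collections with $G$ simple and $X$ of maximal rank.
\end{abstract}

\section{Statement of results}

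Let $G$ be a connected reductive group over an algebraically closed field
$k$ of characteristic $p\ge0$. Let $X$ be a closed connected reductive
subgroup and $P$ a parabolic subgroup with Levi factor $L$. Duckworth
\cite{D2} determined when $\double XGP$ is finite under three hypotheses:
$G$ is classical, $X$ has maximal rank, and $X$ is defined over $\Z$. We
give an answer which needs none of them, and which also measures the size
of the infinite collections.

If an algebraic group $H$ acts on a variety $Y$, let $Y_{(e)}$ be the
union of the orbits of dimension $e$. The \emph{modality} of the action is
\[
\md(H,Y)=\max_{Y_{(e)}\ne\emptyset}\,(\dim Y_{(e)}-e).
\]
This is the largest number of parameters in a family of orbits, and it is
$0$ if and only if there are finitely many orbits. We write $Y^S$ for the
set of fixed points of a subgroup $S$. Its dimension is the largest
dimension of a component.

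\begin{theorem}\label{main}
For all $G$, $X$ and $P$ as above, and in every characteristic,
\[
\md(X,G/P)=\max_S\big(\dim (G/P)^S-\dim C_X(S)/S\big),
\]
where $S$ runs over the tori of $X$, including the trivial one. In
particular, $\double XGP$ is finite if and only if
$\dim (G/P)^S\le\dim C_X(S)/S$ for every torus $S\le X$.
\end{theorem}

The right side can be computed from root systems. Fix maximal tori $T$ of
$X$ and $\tilde T$ of $G$ with $T\le\tilde T$, and conjugate $P$ so that
$\tilde T\le L$. Let $\Phi$, $\Phi(L)$ and $\Phi(X)$ be the root systems
of $G$, $L$ and $X$, and let $W$ be the Weyl group of $G$. For a subspace
$E$ of $\Hom(T,\Gm)\otimes\mathbb Q$, let $\Phi_E$ be the set of roots in
$\Phi$ whose restriction to $T$ lies in $E$. By Lemma~\ref{fixed},
Theorem~\ref{main} says that
\begin{equation}\label{roots}
\md(X,G/P)=\max_{E,\ w\in W}
\Big(\tfrac12|\Phi_E\setminus w\Phi(L)|-|\Phi(X)\cap E|-\dim E\Big).
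\end{equation}
Only the finitely many $E$ spanned by restrictions of roots need be
considered.

A \emph{Levi subsystem} is the intersection of $\Phi$ with a subspace. For
such a subsystem $\Psi$ put
\[
f_P(\Psi)=\tfrac12\max_{w\in W}|\Psi\setminus w\Phi(L)|.
\]

\begin{maincor}\label{consequences}\leavevmode
\begin{enumerate}
\item The number $\md(X,G/P)$ depends only on $\Phi$, $\Phi(L)$, $\Phi(X)$
and the restriction of characters from $\tilde T$ to $T$, and not on $p$.
For $G=\GL(V)$ it is unchanged if the $X$-module $V$ is replaced by one
with the same weights and multiplicities.
\item If $X$ has maximal rank, then $\double XGP$ is finite if and only if
$f_P(\Psi)\le|\Psi\cap\Phi(X)|+\rk\Psi$ for every irreducible Levi
subsystem $\Psi$.
\item Given parabolic subgroups $P^{(1)},\dots,P^{(t)}$, the group $G$ has
finitely many orbits on $\prod_i G/P^{(i)}$ if and only if
$\sum_i f_{P^{(i)}}(\Psi)\le|\Psi|+\rk\Psi$ for every irreducible Levi
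subsystem $\Psi$.
\end{enumerate}
\end{maincor}

For maximal rank subgroups we turn the criterion into a list. We name
subgroups by Lie type. A factor $T_i$ is a central torus of dimension $i$,
and a tilde marks a factor of type $A$ or $D$ made of short roots in
$F_4$ or $G_2$. The maximal parabolic subgroup $P_i$ corresponds to node
$i$ in the numbering of \cite{Bou}. Recall that $X$ is \emph{spherical} if
it has finitely many orbits on the variety of Borel subgroups.

Besides the exceptional groups, one family of classical cases lies outside
\cite{D2}. When $p=2$, a maximal rank subgroup of $\Sp_{2n}$ is a product
of factors $\GL_a$, $C_b=\Sp_{2b}$ and $D_m=\SO_{2m}$ with $m\ge2$. If
there is no factor $D_m$, the subgroup is defined over $\Z$. If there is
at most one factor $C_b$, the corresponding subgroup of $B_n$ under the
special isogeny is defined over $\Z$. We call the remaining subgroups
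\emph{mixed}.

\begin{theorem}\label{list}
Let $G$ be simple, $X$ of maximal rank and $P\ne G$. Assume that $G$ is
exceptional, or that $p=2$, $G=C_n$ and $X$ is mixed. Then $\double XGP$
is finite if and only if $X$ is spherical or one of the following holds:
\begin{enumerate}
\item $G=E_6$, $X\in\{A_2A_2A_2,\ A_5T_1,\ A_4A_1T_1,\ D_4T_2\}$ and
$P\in\{P_1,P_6\}$;
\item $G=E_7$, $X\in\{A_5A_2,\ A_6T_1,\ D_5A_1T_1,\ D_6T_1\}$ and $P=P_7$;
\item $G=F_4$, and
\begin{enumerate}
\item $X\in\{B_3T_1,\ A_3\tilde A_1,\ D_4\}$ and $P=P_1$, or
\item $X\in\{C_3T_1,\ \tilde A_3A_1\ (p=2),\ \tilde D_4\ (p=2)\}$ and
$P=P_4$;
\end{enumerate}
\item $G=C_n$, and
\begin{enumerate}
\item $X=C_{n_1}\cdots C_{n_r}D_m$ and $P=P_1$, or
\item $X=C_{n_1}C_{n_2}D_m$ and $P=P_n$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Together with \cite[Theorem 1]{D2} and the special isogeny, this covers
every maximal rank reductive subgroup of every simple group. For subgroups
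of smaller rank, formula \eqref{roots} decides any given case by a finite
calculation, but we do not produce a list.

\section{History and preliminaries}

The classification of finite double coset collections is a program of
Seitz \cite{Sei}. For $X$ reductive and $P$ parabolic it has been pursued
one family at a time. Irreducible subgroups with finitely many orbits on
subspaces were studied by Kac \cite{Kac2} and by Guralnick, Liebeck,
Macpherson and Seitz \cite{GLMS}, and totally singular subspaces by
Rizzoli \cite{Riz}. Reductive spherical subgroups have been classified in
all characteristics by Knop and R\"ohrle \cite{KR1,KR2}, who also showed
that sphericity is preserved by reduction modulo $p$. Products of flag
varieties are treated in \cite{MWZ,Mat} for classical groups and in
\cite{BDEK} for $F_4$. Double flag varieties $K/Q\times G/P$, with
$K\le G$ reductive and $Q$ parabolic in $K$, are treated in various cases
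in \cite{HNOO,FN}. Theorem~\ref{main} applies to these by embedding $K$
diagonally in $K\times G$.

Two earlier results are especially close to ours. The first is Duckworth's
dimension criterion \cite[Theorem 1.1]{D1}, a sufficient condition for
infiniteness when $X$ has maximal rank. The easy half of
Theorem~\ref{main} is a form of it, and our main point is the converse.
The two Levi subgroups in Theorem~\ref{list}(iii) were announced in
\cite{D1}, and other individual entries may be known. The second close
result is the following.

\begin{example}
Let $\GL_n$ act on a product of flag varieties, and let $S$ be the center
of a Levi subgroup. A component of the fixed point set corresponds to a
decomposition of the dimension vector into summands $\mathbf d_i$. It
contributes $\sum(1-q(\mathbf d_i))$ to the maximum in
Theorem~\ref{main}, where $q$ is the Tits form. Thus we recover the
criterion which Magyar, Weyman and Zelevinsky \cite{MWZ} deduced from
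Kac's theorem on quivers \cite{Kac1}. The recent criterion of Fresse and
Nishiyama \cite{FN} has the same source. Those arguments rely on direct
sum decompositions, which a general pair $X\le G$ does not provide.
\end{example}

Our proof borrows three ideas. The comparison of two direct images at the
boundary of a compactification is modelled on the pseudo-identity functor
of Drinfeld and Gaitsgory; see \cite{GY}. The unipotent invariance of a
limiting sheaf resembles the geometric Jacquet functor of \cite{ENV}.
Restriction to the graph of Frobenius is in the spirit of \cite{DL}.

For a cocharacter $\lambda$ of $T$ put
\[
U_\lambda=\{g\in G\mid \lim_{t\to0}\lambda(t)g\lambda(t)^{-1}=1\},\qquad
Q_\lambda=\{x\in X\mid \lim_{t\to0}\lambda(t)x\lambda(t)^{-1}
\text{ exists}\}.
\]
Note that $U_\lambda$ is formed in $G$, whereas $Q_\lambda$ is a parabolic
subgroup of $X$. We also write $\lambda$ for the image of $\lambda$.

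\begin{lemma}\label{fixed}
Let $S\le T$ be a torus and let $E$ be spanned by the characters of $T$
which are trivial on $S$. Then $\dim C_X(S)/S=|\Phi(X)\cap E|+\dim E$. The
components of $(G/P)^S$ are the flag varieties $C_G(S)wP/P$ for $w\in W$,
and these have dimension $\frac12|\Phi_E\setminus w\Phi(L)|$. Moreover
$G/P=U_\lambda\cdot(G/P)^\lambda$ for every cocharacter $\lambda$ of $T$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition each point of $G/P$ has the form $ucwP$ with
$u\in U_\lambda$ and $c\in C_G(\lambda)$. Its limit under $\lambda(t)$ is
$cwP$. This proves the last claim and describes $(G/P)^\lambda$. For
general $S$ choose $\lambda$ in $S$ with $C_G(\lambda)=C_G(S)$. The
dimensions are found by counting roots.
\end{proof}

\begin{lemma}\label{rosenlicht}
Let a connected group $H$ act on a variety $Y$ with modality $m$.
\begin{enumerate}
\item There is a finite disjoint union $D$ of locally closed subvarieties
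of $Y$ with $\dim D\le m$ and $HD=Y$.
\item For some $e$ there are an irreducible, locally closed, $H$-stable
$Z\subseteq Y_{(e)}$ and a surjective morphism $\phi:Z\to B$ whose fibers
are the orbits, with $\dim B=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Rosenlicht's theorem every irreducible $H$-variety has a dense open
subset with a geometric quotient. For (ii) apply this to a component of
$Y_{(e)}$ of dimension $m+e$. For (i) take a subvariety which is dominant
and quasi-finite over such a quotient, and use Noetherian induction.
\end{proof}

\begin{remarks}\label{sheaves}
Suppose that $k=\overline\F_p$, and let $\Lambda=\overline{\mathbb Q}_\ell$
with $\ell\ne p$. A \emph{complex} is a bounded constructible complex of
$\Lambda$-sheaves, and all functors are derived. A \emph{constituent} of a
complex $K$ is a simple subquotient of one of its perverse cohomology
sheaves $\pH^i(K)$. For $K$ on $V$ we put
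$\beta(V,K)=\sum_i\dim H^i_c(V,K)$. If $H$ acts on $V$, we call $K$
\emph{$H$-invariant} if its pullbacks to $H\times V$ under the action and
under the projection are isomorphic. We use the following published
results.

(a) If $f$ is affine and $K$ is perverse, then $\pH^i(f_*K)=0$ for $i>0$
\cite[4.1.1]{BBD}.

(b) If $f$ is smooth of relative dimension $d$, then $f^*[d]$ is exact for
the perverse $t$-structure. If $f$ is also surjective with connected
fibers, every subquotient of the pullback of a perverse sheaf is again
such a pullback \cite[4.2.4--4.2.6]{BBD}. In particular, if $H$ is
connected, the constituents of an $H$-invariant complex are $H$-invariant.

(c) A simple mixed perverse sheaf over $\F_q$ is pure. Its direct image
under a proper morphism becomes, over $k$, a direct sum of shifted simple
perverse sheaves \cite[5.1.14, 5.3.4, 5.3.8, 5.4.5]{BBD}. Complexes
obtained from constant sheaves by the usual operations are mixed.

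(d) For a complex $K$ on $\A^s$, let $c(K)$ be the maximum, over
$0\le t\le s$, of $\beta(V_t,K)$, where $V_t$ is a geometric generic affine
subspace of dimension $t$. In particular $\beta(\A^s,K)\le c(K)$. Sawin
proved that $c(K\otimes K')\le b_s\,c(K)\,c(K')$, with $b_s$ depending only
on $s$ \cite[Theorem 1.1]{Saw}.
\end{remarks}

\begin{remark}\label{toroidal}
We also use toroidal embeddings, which exist in all characteristics
\cite[\S\S6.1, 6.2]{BK}. Take a fan in $\Hom(\Gm,T)\otimes\mathbb R$ whose
support is a closed Weyl chamber of $X$. Let $A$ be its toric variety,
with affine charts $A_\sigma$ indexed by the cones $\sigma$. Then $X$ is
the dense open orbit of a complete $X\times X$-variety
$\overline X\supseteq A$ with the following properties.

(a) For suitable opposite maximal unipotent subgroups $N^\pm$ of $X$, the
product map $N^-\times A\times N^+\to\overline X$ is an open immersion. The
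preimage of $X$ is $N^-\times T\times N^+$.

(b) The orbits $O_\sigma$ correspond to the cones, with $O_{\{0\}}=X$. If
$\lambda$ is in the relative interior of $\sigma$, then $O_\sigma$ contains
$z_\sigma=\lim_{t\to0}\lambda(t)\in A_\sigma$.

(c) For such $\lambda$ there is a morphism $\rho:O_\sigma\to X/Q_\lambda$
with $\rho(x_1z_\sigma x_2^{-1})=x_2Q_\lambda$.

For $x\in Q_\lambda$ we have
$z_\sigma x=\lim(\lambda(t)x\lambda(t)^{-1})\lambda(t)\in Xz_\sigma$. Hence
the fiber of $\rho$ over the base point is $Xz_\sigma$.
\end{remark}

\section{Finiteness}

This section proves the inequality $\le$ in Theorem~\ref{main}. Put
$Y=G/P$ and $m=\md(X,Y)$. Until Corollary~\ref{upper} we assume that
$k=\overline\F_p$. We write $F$ for the $q$-power Frobenius morphism of a
variety defined over $\F_q$.

The plan is as follows. A family of orbits with $m$ parameters gives a
perverse sheaf on $Y\times Y$ whose Betti numbers along the graph of $F^n$
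grow at least like $q^{nm}$. If $m>\dim Y-\dim X$, this sheaf must come
from the boundary of $\overline X$. There the growth is controlled by the
action of some $C_X(\lambda)$ on $Y^\lambda$. We begin with two estimates.

\begin{lemma}\label{graph}
Let $D$ be a variety over $\F_q$ and $K$ a complex on $D\times D$. Then
$\beta(D,(1,F^n)^*K)=O(q^{n\dim D})$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Since $\beta$ is subadditive over a stratification, we may assume that
there is an \'etale morphism $h:D\to\A^s$ over $\F_q$, with $s\le\dim D$.
Let $\Gamma_n\subseteq\A^{2s}$ be the graph of $F^n$. Then
$(h\times h)^{-1}(\Gamma_n)$ is \'etale and separated over the first factor
$D$. The graph of $F^n$ on $D$ is a section, so it is open and closed in
$(h\times h)^{-1}(\Gamma_n)$. With $K'=(h\times h)_!K$ we obtain
\[
\beta(D,(1,F^n)^*K)\le\beta(\Gamma_n,K')
=\beta(\A^{2s},K'\otimes\Lambda_{H_1}\otimes\dots\otimes\Lambda_{H_s}),
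\]
where $H_i$ is the hypersurface $z_{s+i}=z_i^{q^n}$.

A generic point misses $H_i$, and a generic line meets it in $q^n$ points.
On a generic affine subspace of dimension $t\ge2$, the functions $z_i$ and
$z_{s+i}$ are part of a system of affine coordinates, so the intersection
with $H_i$ is $\A^{t-1}$. Thus $c(\Lambda_{H_i})=q^n$. By
Remark~\ref{sheaves}(d) the displayed number is at most
$b_{2s}^s\,c(K')\,q^{ns}$.
\end{proof}

\begin{lemma}\label{cyclic}
Let $D$ and a complex $K$ on $D\times Y$ be defined over $\F_q$. Let
$\tau:V'\to V$, $f:V'\to D$ and $g:V'\to Y$ be morphisms of $k$-varieties,
with $\tau$ surjective. Suppose that $K_1,K_2,\dots$ are complexes on $V$
with $\tau^*K_n\cong(f,F^n\circ g)^*K$. Then
$\beta(V,K_n)=O(q^{n\dim D})$.
\end{lemma}

\begin{proof}
Suppose first that $\tau$ is the identity. Let
\[
V_n=\{(z,v)\in D\times V\mid F^n(z)=f(v)\}.
\]
The projection $V_n\to V$ is a base change of $F^n:D\to D$. It is therefore
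a universal homeomorphism and does not change cohomology. The pullback of
$K_n$ to $V_n$ is the pullback of $K$ under
$(z,v)\mapsto(F^n(z),F^n(g(v)))$. Since $K$ is defined over $\F_q$, we have
$(F^n\times F^n)^*K\cong K$, so this is the restriction of
$(1\times g)^*K$ to $V_n$.

Now $V_n$ is the preimage of the graph of $F^n$ under
$1\times f:D\times V\to D\times D$. Base change gives
\[
\beta(V,K_n)=\beta(D,(1,F^n)^*K'),\qquad K'=(1\times f)_!(1\times g)^*K.
\]
As $K'$ does not depend on $n$, Lemma~\ref{graph} applies.

In general, spread out a closed point of a generic fiber of $\tau$. This
gives a nonempty open $V^0\subseteq V$ and a finite flat surjection
$V^1\to V^0$ which factors through $\tau$. By the trace map, $K_n|_{V^0}$
is a direct summand of the direct image of $K_n|_{V^1}$. Hence
$\beta(V^0,K_n)\le\beta(V^1,K_n)$, which is $O(q^{n\dim D})$ by the first
case. Noetherian induction on $V$ finishes the proof.
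\end{proof}

For the next results put $d=\dim X+\dim Y$ and $r=m+\dim X-\dim Y$, and let
\[
\pi:X\times Y\to Y\times Y,\qquad \pi(x,y)=(y,xy).
\]

\begin{lemma}\label{family}
There are a simple subquotient $\cF$ of $\pH^r(\pi_!\Lambda[d])$ and an
irreducible $m$-dimensional locally closed subvariety $B_1\subseteq Y$ with
the following property. If $\F_q$ contains a certain finite field, then for
all $n\ge1$,
\[
\beta(B_1,(1,F^n)^*\cF)\ge|B_1(\F_{q^n})|.
\]
\end{lemma}

\begin{proof}
Put $K=\pi_!\Lambda[d]$. The set $\pi(X\times Y_{(e)})$ has dimension
$\dim Y_{(e)}+e\le m+2e$, and the fibers of $\pi$ over it have dimension
$\dim X-e$. At its points, the highest degree in which the stalk of $K$ is
nonzero is therefore
\[
2(\dim X-e)-d=r-(m+2e).
\]
It follows that $\dim\operatorname{supp}\mathcal H^j(K)\le r-j$ for all
$j$. In other words, $\pH^i(K)=0$ for $i>r$.

Take $\phi:Z\to B$ and $e$ as in Lemma~\ref{rosenlicht}(ii), and let
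\[
R=\pi(X\times Z)=\{(y,y')\in Z\times Z\mid\phi(y)=\phi(y')\}.
\]
This is irreducible of dimension $m+2e$, and $\mathcal H^{r-\dim R}(K)$ is
nonzero at its generic point. At that point the perverse truncation of $K$
in degrees below $r$ has no cohomology in degrees $\ge r-\dim R$. So some
simple subquotient $\cF$ of $\pH^r(K)$ has
$\mathcal H^{-\dim R}(\cF)\ne0$ there. By the strict support condition for
simple perverse sheaves, the support of $\cF$ is exactly $\overline R$.

The complex $K$ is $X\times X$-invariant, and hence so is $\cF$. Since
$X\times X$ is transitive on each fiber of $R\to B$, we may shrink $B$ so
that $\cF$ has nonzero stalk at every point of $R$. Choose an irreducible
locally closed $B_1\subseteq Z$ which is dominant and quasi-finite over
$B$, and take all these varieties and maps to be defined over $\F_q$.

We have $\overline R\cap(Z\times Z)=R$. Thus the stalk of $(1,F^n)^*\cF$ at
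$b\in B_1$ is nonzero exactly when $\phi(b)\in B(\F_{q^n})$. This is a
finite set of points, and it contains $B_1(\F_{q^n})$.
\end{proof}

Now choose a fan as in Remark~\ref{toroidal}, fine enough that no root of
$G$, restricted to $T$, takes both positive and negative values on any one
cone. Let $X\times X$ act on $\overline X\times Y\times Y$ by
\[
(x_1,x_2)\cdot(z,y,y')=(x_1zx_2^{-1},\,x_2y,\,x_1y').
\]
The subvariety $\Gamma=\{(x,y,xy)\mid x\in X,\ y\in Y\}$ is stable. Let $j$
be its inclusion and put $\cJ=j_*\Lambda[d]$. By smooth base change $\cJ$
is $X\times X$-invariant.

\begin{lemma}\label{boundary}
Let $\sigma$ be a cone and $\lambda$ a cocharacter in its relative
interior. Put $U=U_\lambda$, $Q=Q_\lambda$ and
$\cM=(\rho\times1\times1)_!(\cJ|_{O_\sigma\times Y\times Y})$. Define
\[
a:X\times U\times Y\times Y\to X/Q\times Y\times Y,\qquad
a(x,u,y,y')=(xQ,\,xuy,\,y').
\]
Then $a^*\cM$ is the pullback of a complex on $Y\times Y$ under the
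projection.
\end{lemma}

\begin{proof}
Let $j_T$ be the inclusion of $\Gamma_T=\{(t,y,ty)\mid t\in T,\ y\in Y\}$ in
$A_\sigma\times Y\times Y$. By Remark~\ref{toroidal}(a), the action map
\[
N^-\times N^+\times(A_\sigma\times Y\times Y)\to\overline X\times Y\times Y
\]
is an open immersion, and it pulls $\Gamma$ back to
$N^-\times N^+\times\Gamma_T$. By smooth base change the restriction of
$\cJ$ to $A_\sigma\times Y\times Y$ is $j_{T*}\Lambda[d]$.

As a variety, $U$ is the product of the root groups of $G$ for the roots
$\alpha$ with $\langle\alpha,\lambda\rangle>0$. By our choice of fan each
such $\alpha$ is nonnegative on $\sigma$. Hence $\alpha|_T$ extends to a
regular function on $A_\sigma$, and this function vanishes at $z_\sigma$.
So $(t,u)\mapsto tut^{-1}$ extends to a morphism
$\kappa:A_\sigma\times U\to U$ with $\kappa(z_\sigma,u)=1$. The rule
\[
u\cdot(z,y,y')=(z,\,uy,\,\kappa(z,u)y')
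\]
defines an action of $U$ on $A_\sigma\times Y\times Y$ which preserves
$\Gamma_T$. Thus $j_{T*}\Lambda$ is invariant for this action. It follows
that $\cJ|_{\{z_\sigma\}\times Y\times Y}$ is invariant for the action of
$U$ on the first copy of $Y$ alone. From now on $U$ acts in this way.

Let $O'=Xz_\sigma$ be the fiber of $\rho$ over the base point. Invariance
under $X\times1$ shows that $\cJ|_{\{z\}\times Y\times Y}$ is $U$-invariant
for each $z\in O'$. Let $K$ be the pullback of $\cJ|_{O'\times Y\times Y}$
under the action map of $U$, and let $\pr$ be the projection which forgets
$U$. Then $K$ is constant on each fiber of $\pr$. The adjunction map
$K\to\pr^!\pr_!K$ commutes with restriction to fibers, because $\pr$ is
smooth. It is an isomorphism on each fiber, because $U$ is an affine space.
So $K$ is a pullback under $\pr$. Restricting to $u=1$, we see that
$\cJ|_{O'\times Y\times Y}$ is $U$-invariant. By base change, so is
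$\cM_0=\cM|_{\{Q\}\times Y\times Y}$.

Finally, invariance of $\cJ$ under $1\times X$ and base change show that
the pullback of $\cM$ under $(x,y,y')\mapsto(xQ,xy,y')$ is the pullback of
$\cM_0$ under the projection. Combined with the $U$-invariance of $\cM_0$,
this proves the lemma.
\end{proof}

\begin{prop}\label{step}
If $m>\dim Y-\dim X$, then $m\le\md(C_X(\lambda),Y^\lambda)$ for some
nontrivial cocharacter $\lambda$ of $T$.
\end{prop}

\begin{proof}
The hypothesis says that $r\ge1$. Take $\cF$ and $B_1$ from
Lemma~\ref{family}. Put $\partial=\overline X\setminus X$. The cone of
$j_!\Lambda[d]\to\cJ$ is the restriction of $\cJ$ to
$\partial\times Y\times Y$. Since $\overline X$ is complete, projection to
$Y\times Y$ gives a distinguished triangle
\[
\pi_!\Lambda[d]\longrightarrow\pi_*\Lambda[d]\longrightarrow
K_\partial=\pr_!(\cJ|_{\partial\times Y\times Y}).
\]
The morphism $\pi$ is affine, since $X$ is affine. So
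$\pH^r(\pi_*\Lambda[d])=0$ by Remark~\ref{sheaves}(a), and
$\pH^{r-1}(K_\partial)$ surjects onto $\pH^r(\pi_!\Lambda[d])$. Hence $\cF$
is a constituent of $K_\partial$.

Stratify $\partial$ by orbits. Then $\cF$ is a constituent of
$\pr_!(\cJ|_{O_\sigma\times Y\times Y})$ for some $\sigma\ne\{0\}$. In the
notation of Lemma~\ref{boundary}, this complex is $\pr_*\cM$, where $\pr$
now denotes the proper morphism $X/Q\times Y\times Y\to Y\times Y$.

Choose $q$ so that everything so far is defined over $\F_q$. Among the
constituents of $\cM$ over $\F_q$ there is one, say $\cP$, such that $\cF$
is a constituent of $\pr_*\cP$ over $k$. By Remark~\ref{sheaves}(c), a
shift of $\cF$ is then a direct summand of $\pr_*\cP$. Let $K_n$ be the
pullback of $\cP$ to $V=X/Q\times B_1$ under
$(xQ,b)\mapsto(xQ,b,F^n(b))$. Base change gives
\begin{equation}\label{summand}
\beta(B_1,(1,F^n)^*\cF)\le\beta(V,K_n).
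\end{equation}

The morphism $a$ is smooth. By Lemma~\ref{boundary} and
Remark~\ref{sheaves}(b), $a^*\cP$ is the pullback of a complex $\cP_0$ on
$Y\times Y$. Setting $x=u=1$ shows that
$\cP_0\cong\cP|_{\{Q\}\times Y\times Y}$, so $\cP_0$ is defined over $\F_q$.

Put $m'=\md(C_X(\lambda),Y^\lambda)$. By Lemma~\ref{rosenlicht}(i) choose
$D$ with $\dim D\le m'$ and $C_X(\lambda)D=Y^\lambda$. Enlarge $\F_q$ so
that $D$ is defined over it. Let
\[
V'=\{(x,u,z)\in X\times U\times D\mid xuz\in B_1\},
\]
and define $\tau(x,u,z)=(xQ,xuz)$, $f(x,u,z)=z$ and $g(x,u,z)=xuz$. By
Lemma~\ref{fixed} we have $Y=UC_X(\lambda)D=C_X(\lambda)UD$. As
$C_X(\lambda)\le Q$, the map $\tau:V'\to V$ is surjective. The complex
$\tau^*K_n$ is the pullback of $a^*\cP$ under
$(x,u,z)\mapsto(x,u,z,F^n(xuz))$. Therefore
\[
\tau^*K_n\cong(f,F^n\circ g)^*(\cP_0|_{D\times Y}),
\]
and Lemma~\ref{cyclic} gives $\beta(V,K_n)=O(q^{nm'})$.

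By \eqref{summand} and Lemma~\ref{family} we conclude that
$|B_1(\F_{q^n})|=O(q^{nm'})$. By the Lang--Weil estimate
$|B_1(\F_{q^n})|\sim q^{nm}$. Hence $m\le m'$.
\end{proof}

\begin{cor}\label{upper}
Over any algebraically closed field there is a torus $S\le X$ with
$\md(X,Y)\le\dim Y^S-\dim C_X(S)/S$.
\end{cor}

\begin{proof}
First let $k=\overline\F_p$. We use induction on the rank of $X$. If
$m\le\dim Y-\dim X$, take $S=1$. This includes the case $X=1$.

Otherwise take $\lambda$ from Proposition~\ref{step}, and a component $Y'$
of $Y^\lambda$ with $m\le\md(C_X(\lambda),Y')$. By Lemma~\ref{fixed}, $Y'$
is a flag variety of $C_G(\lambda)/\lambda$. The image $X'$ of
$C_X(\lambda)$ in this group is connected, reductive and of smaller rank
than $X$. By induction there is a torus $S'\le X'$ with
\[
m\le\dim (Y')^{S'}-\dim C_{X'}(S')/S'.
\]
Let $S$ be its preimage in $C_X(\lambda)$. Then $S$ is a torus and $C_X(S)$
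maps onto $C_{X'}(S')$, so $\dim C_X(S)/S=\dim C_{X'}(S')/S'$. Since
$(Y')^{S'}\subseteq Y^S$, this $S$ has the required property.

Now let $k$ be arbitrary. Take split forms over $\Z$ of $G$, $P$, $X$ and
the tori. The inclusion of $(X,T)$ in $(G,\tilde T)$ is defined, and is a
closed immersion, over some finitely generated subring $k_0$ of $k$. The
right side of \eqref{roots} is the same at all geometric points of
$\operatorname{Spec}k_0$. The left side equals $\dim I-\dim X$, where
$I=\{(x,y)\in X\times Y\mid xy=y\}$. So it is constant on a dense open
subset of $\operatorname{Spec}k_0$. This subset contains a point with
finite residue field, where the inequality has been proved.
\end{proof}

\section{Infiniteness}

The reverse inequality is elementary. For maximal rank subgroups it is
essentially Duckworth's criterion \cite[Theorem 1.1]{D1}.

\begin{lemma}\label{lower}
For every torus $S\le X$ we have $\md(X,Y)\ge\dim Y^S-\dim C_X(S)/S$.
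\end{lemma}

\begin{proof}
Put $C=C_X(S)$ and let $y\in Y^S$. Choose a maximal torus $T_y$ of the
stabilizer $X_y$ containing $S$, and a maximal torus $T'$ of $X$ containing
$T_y$. Suppose that $x^{-1}y\in Y^S$. Then $xSx^{-1}\le X_y$. Multiplying
$x$ on the left by an element of $X_y$, we may assume that
$xSx^{-1}\le T_y$. Now $T'$ and $x^{-1}T'x$ are maximal tori of $C$, so
$x\in N_X(T')C$. Since $N_X(T')/T'$ is finite, $Xy\cap Y^S$ is a finite
union of $C$-orbits. Its dimension is thus at most $\dim C/S$.

Choose $e$ so that $Z=Y^S\cap Y_{(e)}$ has dimension $\dim Y^S$. The fibers
of the action map $X\times Z\to Y_{(e)}$ have dimension at most
$(\dim X-e)+\dim C/S$. Hence $\dim Y_{(e)}-e\ge\dim Y^S-\dim C/S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and
Corollary~\ref{consequences}]
The theorem follows from Corollary~\ref{upper} and Lemma~\ref{lower}, and
formula \eqref{roots} then follows from Lemma~\ref{fixed}. Replacing $E$ by
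the span of the restrictions of $\Phi_E$ does not decrease the expression
in \eqref{roots}, so only such spans are needed. Part (i) of the corollary
is now clear.

For (ii), these $E$ are the spans of the Levi subsystems. For fixed $w$ the
expression in \eqref{roots} is additive over the irreducible components of
the subsystem, and those components are again Levi subsystems. Part (iii)
is the same argument for the diagonal subgroup $G\le G^t$.
\end{proof}

\begin{remark}
The hypothesis that $X$ is reductive cannot be dropped. The group of
translations of $\A^2$ acts on $\mathbb P^2$ and fixes each point at
infinity, so it has infinitely many orbits. Its only torus is trivial, and
this torus satisfies the inequality in Theorem~\ref{main}.
\end{remark}

\section{Maximal rank subgroups}

We now prove Theorem~\ref{list}. Assume that $G$ is simple, $X$ has maximal
rank and $P\ne G$, and write $\Sigma=\Phi(X)$. Then $\Sigma$ is stable under
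its own reflections. It is a closed subsystem of $\Phi$, except possibly
when $p=2$ and $\Phi$ is doubly laced, or $p=3$ and $G=G_2$. By
Corollary~\ref{consequences}(ii) we must decide when
\begin{equation}\label{test}
f_P(\Psi)\le|\Psi\cap\Sigma|+\rk\Psi
\end{equation}
holds for all irreducible Levi subsystems $\Psi$. Table~\ref{cases} shows
where each group is handled.

\begin{table}[ht]
\caption{Cases of Theorem~\ref{list}}\label{cases}
\[
\begin{array}{ll}
\hline
G&\text{Proof}\\
\hline\hline
E_6,\ E_7,\ E_8&\text{Corollary \ref{typeE}}\\
F_4,\ G_2&\text{Lemma \ref{typeF}}\\
C_n\ (p=2)&\text{Lemma \ref{typeC}}\\
\hline
\end{array}
\]
\end{table}

\begin{remarks}\label{tools}
(a) Let $G$ be $C_n$ or $F_4$. The subsystems of type $B_2$ are conjugate
Levi subsystems, and they do not all lie in $\Phi(L)$. Hence
$f_P(B_2)\ge3$, and finiteness forces $\Sigma$ to meet every $B_2$.

(b) Let $\Psi$ be irreducible and simply laced, and let $\Theta$ be a
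subsystem. If $\Sigma$ meets every conjugate of $\Theta$ in $\Psi$, then
$|\Psi\cap\Sigma|\ge2|\Psi|/|\Theta|$. This follows by averaging, since the
Weyl group of $\Psi$ is transitive on $\Psi$.

(c) We quote the following from \cite[Theorems 1.2 and 1.3]{D1}. In type
$E$, the subgroup $X$ is spherical if and only if $\Sigma$ meets every
$A_2$. The only spherical proper Levi subgroups in type $E$ are
$D_5T_1\le E_6$ and $E_6T_1\le E_7$, and if $\double XGP$ is finite then
$X$ or $L$ is spherical. The subgroups $B_4$ and $C_3A_1$ of $F_4$, and
$A_2$ and $A_1\tilde A_1$ of $G_2$, are spherical. So are their images under
special isogenies.
\end{remarks}

\begin{lemma}\label{A3}
Let $G=E_n$ with $n\in\{6,7\}$, and let $P=P_n$. Then $\double XGP$ is
finite if and only if $\Sigma$ meets every subsystem of type $A_3$.
\end{lemma}

\begin{proof}
The subsystems of type $A_3$ are Levi subsystems and are all conjugate
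\cite{Dyn}. The one with base
$\alpha_2,\ \alpha_4+\dots+\alpha_n,\ \alpha_3$ meets $\Phi(L)$ in
$A_1A_1$. So $f_P(A_3)\ge4$, and the condition is necessary.

Conversely, $\Phi(L)$ consists of the roots orthogonal to a minuscule
weight. Hence $f_P(\Psi)$ is at most the largest dimension of a minuscule
flag variety of type $\Psi$. This settles \eqref{test} in rank at most $2$.
If $\Psi$ has rank $s\ge3$, then $|\Psi\cap\Sigma|\ge|\Psi|/6$ by
Remark~\ref{tools}(b). We have
\[
\begin{array}{c|cccc}
\Psi&A_s&D_s&E_6&E_7\\ \hline
\text{bound for }f_P(\Psi)&(s+1)^2/4&s(s-1)/2&16&27\\
s+|\Psi|/6&s+s(s+1)/6&s+s(s-1)/3&18&28
\end{array}
\]
where $s\ge4$ for $D_s$. Since $s\le7$, the upper entry in each column is
at most the lower one.
\end{proof}

\begin{lemma}\label{mod3}
Let $\Phi$ have type $E$. Suppose that $\Sigma$ meets every $A_3$ but is
disjoint from a subsystem $\Theta$ of type $A_2$. Then
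$\Sigma=\Phi\cap\ker\theta$ for some homomorphism $\theta:\Z\Phi\to\Z/3$.
\end{lemma}

\begin{proof}
Give the roots square length $2$. Write $\Theta=\{\eps_i-\eps_j\mid i\ne j\}$
with $i,j\in\Z/3$ and $\sum\eps_i=0$. Let $\Theta^\perp$ be the set of roots
orthogonal to $\Theta$. The remaining roots are $\pm(\eps_i+\nu)$, where
$i\in\Z/3$ and $\nu$ runs over a set $M$ of vectors orthogonal to $\Theta$.

We have $(\nu,\nu)=\frac43$. For $\nu\ne\nu'$, the inner products of
$\eps_0+\nu$ with $\eps_0+\nu'$ and with $\eps_1+\nu'$ show that
$(\nu,\nu')$ is $\frac13$ or $-\frac23$. In the second case
$-\nu-\nu'\in M$. The roots not orthogonal to $\Theta$ span a $W$-stable
subspace, hence the whole space. So each $\delta\in\Theta^\perp$ is
non-orthogonal to some member of $M$, and is therefore a difference
$\nu-\nu'$.

For fixed $\nu$, the roots $\pm(\eps_i+\nu)$ together with $\Theta$ form an
$A_3$. Thus $\eps_i+\nu\in\Sigma$ for some $i=c(\nu)$. This $i$ is unique,
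because $\Sigma$ is closed and misses $\Theta$. We claim that
\begin{equation}\label{line}
\nu_1+\nu_2+\nu_3=0\quad\Longrightarrow\quad c(\nu_1)+c(\nu_2)+c(\nu_3)=0.
\end{equation}
This is clear if the three values agree. If, say, $c(\nu_1)\ne c(\nu_2)$,
then adding the two corresponding roots of $\Sigma$ shows that $c(\nu_3)$ is
the third element of $\Z/3$.

Define an odd function $\theta$ on $\Phi$ by
\[
\theta(\eps_i-\eps_j)=i-j,\qquad\theta(\eps_i+\nu)=i-c(\nu),\qquad
\theta(\nu-\nu')=c(\nu')-c(\nu).
\]
To see that the last rule is well defined, let $\delta=\nu-\nu'=\mu-\mu'$
with $\nu\ne\mu$. Then $(\nu,\delta)=1$, so $(\nu,\mu')=(\nu,\mu)-1$. This
forces $(\nu,\mu')=-\frac23$. Hence $-\nu-\mu'=-\mu-\nu'$ lies in $M$, and
\eqref{line} gives $c(\nu)+c(\mu')=c(\mu)+c(\nu')$.

Next, $\theta$ sums to zero on any three roots with sum zero. This follows
from the definition and \eqref{line}, unless all three lie in
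$\Theta^\perp$. In that case some $\nu\in M$ has inner products $-1,0,1$
with them. Number them $\delta_1,\delta_2,\delta_3$ in this order. Then
$\nu$, $\nu+\delta_1$ and $\nu+\delta_1+\delta_2=\nu-\delta_3$ lie in $M$,
and the sum telescopes.

By induction on height, $\theta$ agrees with the homomorphism determined by
its values on the simple roots. Finally, since $\Sigma$ is closed, a root
$\nu-\nu'$ lies in $\Sigma$ exactly when $c(\nu)=c(\nu')$. So
$\Sigma=\Phi\cap\ker\theta$.
\end{proof}

\begin{cor}\label{typeE}
Theorem~\ref{list} holds in type $E$.
\end{cor}

\begin{proof}
Suppose that $X$ is not spherical. By Remark~\ref{tools}(c) we need only
consider $P_1$ and $P_6$ in $E_6$, and $P_7$ in $E_7$. The first two have
conjugate Levi factors, so they behave alike.

For any homomorphism $\theta:\Z\Phi\to\Z/3$, the kernel meets every $A_3$,
because among any four elements of $\Z/3$ two are equal. By
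Lemmas~\ref{A3} and~\ref{mod3}, finiteness therefore holds exactly when
$\Sigma$ is the root system of the centralizer of an element of order $3$
in the complex adjoint group. These are read from the extended Dynkin
diagram \cite[\S8.6]{Kac3}. They are $A_2A_2A_2$, $A_5$, $A_4A_1$, $D_4$,
$D_5$ in $E_6$, and $A_5A_2$, $A_6$, $D_5A_1$, $D_6$, $E_6$ in $E_7$. Each
type forms a single conjugacy class \cite{Dyn}, and the last entry of each
list is spherical.
\end{proof}

\begin{lemma}\label{typeF}
Theorem~\ref{list} holds for $G_2$ and $F_4$.
\end{lemma}

\begin{proof}
For $G_2$, condition \eqref{test} with $\Psi=\Phi$ gives $|\Sigma|\ge4$. So
$\Sigma$ is $A_1\tilde A_1$, $A_2$, $\tilde A_2$ or $G_2$, and $X$ is
spherical.

Let $G=F_4$. We first find the $\Sigma$ which meet every long $A_2$ and
every $B_2$. By Remark~\ref{tools}(b) such a $\Sigma$ has at least $8$ long
roots, so its long roots form $D_4$, $A_3$ or $A_1^4$.

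In the first case $\Sigma$ is $D_4$, $B_4$ or $F_4$.

In the second case use the usual coordinates, and take the long roots of
$\Sigma$ to be $\pm e_i\pm e_j$ with $i,j\le3$. Reflection in a root
$\frac12(\pm1,\pm1,\pm1,\pm1)$ does not preserve this set, so the short
roots of $\Sigma$ are among the $\pm e_i$. The $B_2$ spanned by $e_i$ and
$e_4$ shows that $e_i$ or $e_4$ lies in $\Sigma$, for each $i\le3$. Every
other $B_2$, and every long $A_2$, contains a long root of $\Sigma$. So the
possibilities are exactly $A_3\tilde A_1$, $B_3$ and $B_3\tilde A_1$.

In the third case choose coordinates in which the long roots of $\Sigma$
are $\pm2\eps_i$ and the short roots of $\Phi$ are $\pm\eps_i\pm\eps_j$.
Then $\Sigma$ is a product of systems of type $C$, given by a partition of
$\{1,2,3,4\}$. For each splitting $ij|kl$, the $B_2$ spanned by
$\eps_i+\eps_j$ and $\eps_k+\eps_l$ shows that one of the two pairs lies in
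a block. Hence some block has size at least $3$, and $\Sigma$ is $C_3A_1$ or
$C_4$.

Thus $X$ is spherical, or $\Sigma$ is one of $D_4$, $B_3$ and
$A_3\tilde A_1$.

Now let $P=P_1$. The conjugates of $\Phi(L)$ are the sets $\gamma^\perp$ with
$\gamma$ a long root. A long $A_2$ containing $\gamma$ misses $\gamma^\perp$,
so $f_P(A_2)=3$. Together with Remark~\ref{tools}(a), this shows that
finiteness forces $\Sigma$ into the list just found.

Conversely, let $\Sigma$ be $D_4$, $B_3$ or $A_3\tilde A_1$. Since
$\langle\alpha,\gamma^\vee\rangle\in\{0,\pm1\}$ for $\alpha\ne\pm\gamma$, the
set $\gamma^\perp$ meets every $\tilde A_2$ and every $B_2$. So \eqref{test}
holds in rank at most $2$. No root of $B_3$ or $C_3$ lies in all three of
its subsystems of type $B_2$. Hence each of $\Sigma$ and $\gamma^\perp$
contains at least $4$ of its $18$ roots, and \eqref{test} follows from
$7\le4+3$. For $\Psi=\Phi$ we have $f_P(\Psi)=15$ and $|\Sigma|\ge14$. This
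proves (iii)(a).

Condition \eqref{test} is unchanged on passing to dual root systems. This
exchanges $P_1$ with $P_4$ and gives (iii)(b). The subsystems
$\tilde A_3A_1$ and $\tilde D_4$ are not closed, and occur precisely when
$p=2$.

For any other $P$, the Levi factor has fewer than $8$ roots of each length.
By Remark~\ref{tools}(b) it misses some $A_2$ and some $\tilde A_2$. So
finiteness forces $\Sigma$ to lie both in the list above and in its dual.
Then $X$ is spherical.
\end{proof}

\begin{lemma}\label{typeC}
Theorem~\ref{list} holds for the mixed subgroups of $C_n$.
\end{lemma}

\begin{proof}
Suppose that $\double XGP$ is finite. A mixed subgroup lies in a product of
three nontrivial symplectic groups, so $P\in\{P_1,P_n\}$ by
\cite[Theorem 1]{D2}. If $X$ had two factors which are not symplectic, one
coordinate from each would span a $B_2$ disjoint from $\Sigma$, contrary to
Remark~\ref{tools}(a). So $X=C_{n_1}\cdots C_{n_r}D_m$ with $r\ge2$. If
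$r\ge3$, then $X$ lies in a product of four nontrivial symplectic groups,
and the same theorem excludes $P_n$.

It remains to verify \eqref{test}. An irreducible Levi subsystem $\Psi$
involves some $s$ of the coordinates, and has type $A_{s-1}$ or $C_s$.

Let $P=P_1$. Then $f_P(A_{s-1})\le s-1$ and $f_P(C_s)=2s-1$. If $\Psi=C_s$
and $t$ of its coordinates belong to $D_m$, then
\[
|\Psi\cap\Sigma|\ge2(s-t)+2t(t-1)\ge2(s-1).
\]
So \eqref{test} holds.

Let $P=P_n$ and $X=C_{n_1}C_{n_2}D_m$. Let $s_1,s_2,s_3$ be the numbers of
coordinates of $\Psi$ in the three factors. For $\Psi=A_{s-1}$ the right
side of \eqref{test} is $\sum s_i^2-1$, while
$f_P(\Psi)\le s^2/4<\sum s_i^2$. For $\Psi=C_s$ we have
$f_P(\Psi)=s+s(s-1)/2$, and
\[
|\Psi\cap\Sigma|=2\big(s_1^2+s_2^2+(s_3-\tfrac12)^2\big)-\tfrac12
\ge\tfrac23s(s-1)-\tfrac13.
\]
Being an integer, this is at least $s(s-1)/2$. So \eqref{test} holds in both
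cases.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDEK} D. Barbasch, S. Da Silva, B. Elek and G. G. Krishnan,
\emph{Finite type multiple flag varieties of exceptional groups},
arXiv:1708.06341.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux
pervers}, Ast\'erisque 100 (1982).

\bibitem{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres
IV--VI}, Hermann, 1968.

\bibitem{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in
geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive
groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{D1} W. E. Duckworth, \emph{Infiniteness of double coset collections
in algebraic groups}, J. Algebra 273 (2004); arXiv:math/0305256.

\bibitem{D2} W. E. Duckworth, \emph{A classification of certain finite
double coset collections in the classical groups}, Bull. London Math. Soc.
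36 (2004); arXiv:math/0309446.

\bibitem{Dyn} E. B. Dynkin, \emph{Semisimple subalgebras of semisimple Lie
algebras}, Amer. Math. Soc. Transl. (2) 6 (1957).

\bibitem{ENV} M. Emerton, D. Nadler and K. Vilonen, \emph{A geometric
Jacquet functor}, Duke Math. J. 125 (2004).

\bibitem{FN} L. Fresse and K. Nishiyama, \emph{Double flag varieties of Levi
type with a finite number of orbits}, arXiv:2609.21092.

\bibitem{GY} D. Gaitsgory and A. Yom Din, \emph{An analog of the
Deligne--Lusztig duality for $(\mathfrak g,K)$-modules}, Adv. Math. 333
(2018).

\bibitem{GLMS} R. Guralnick, M. Liebeck, D. Macpherson and G. Seitz,
\emph{Modules for algebraic groups with finitely many orbits on subspaces},
J. Algebra 196 (1997).

\bibitem{HNOO} X. He, K. Nishiyama, H. Ochiai and Y. Oshima, \emph{On orbits
in double flag varieties for symmetric pairs}, Transform. Groups 18 (2013).

\bibitem{Kac1} V. Kac, \emph{Infinite root systems, representations of
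graphs and invariant theory}, Invent. Math. 56 (1980).

\bibitem{Kac2} V. Kac, \emph{Some remarks on nilpotent orbits}, J. Algebra
64 (1980).

\bibitem{Kac3} V. Kac, \emph{Infinite dimensional Lie algebras}, third
edition, Cambridge University Press, 1990.

\bibitem{KR1} F. Knop and G. R\"ohrle, \emph{Spherical subgroups in simple
algebraic groups}, Compos. Math. 151 (2015).

\bibitem{KR2} F. Knop and G. R\"ohrle, \emph{Spherical subgroups in
reductive algebraic groups}, arXiv:2607.03864.

\bibitem{MWZ} P. Magyar, J. Weyman and A. Zelevinsky, \emph{Multiple flag
varieties of finite type}, Adv. Math. 141 (1999); \emph{Symplectic multiple
flag varieties of finite type}, J. Algebra 230 (2000).

\bibitem{Mat} T. Matsuki, \emph{Orthogonal multiple flag varieties of finite
type} I, J. Algebra 425 (2015); II, arXiv:1903.06335.

\bibitem{Riz} A. Rizzoli, \emph{Finite singular orbit modules for algebraic
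groups}, arXiv:1907.06755; \emph{Modules for algebraic groups with finitely
many orbits on totally singular $2$-spaces}, arXiv:2105.01431.

\bibitem{Saw} W. Sawin, with A. Forey, J. Fres\'an and E. Kowalski,
\emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023);
arXiv:2101.00635.

\bibitem{Sei} G. Seitz, \emph{Double cosets in algebraic groups}, in
Algebraic groups and their representations (Cambridge, 1997), Kluwer, 1998.

\end{thebibliography}

\end{document}
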